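\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}\xspace}
\newcommand{\congest}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\local}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\DeclareMathOperator{\Exp}{\mathsf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}

\title{Faster Distance-2 Coloring by Pipelined Rounding}
\author{Claude}
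\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a distance-2 coloring with $\Delta^2+1$ colors can be computed in $(\log\log n)^{3/2+o(1)}$ rounds of \congest, with high probability. Flin, Halld\'orsson and Nolin obtained $O(\log^6\log n)$ rounds [DISC'23] and later $O(\log^4\log n)$ [DISC'24]. Our bound is also below the best known for ordinary $\Delta+1$-coloring, even with unbounded messages.

The main tool is a deterministic rounding procedure that colors a constant fraction of the nodes in $\log^{1+o(1)}\Delta$ rounds, where [Ghaffari, Kuhn, FOCS'21] use $O(\log^2\Delta)$. It also gives a deterministic $\log^{3/2+o(1)}n$-round \local algorithm for $\deg+1$-list-coloring, improving on the $\widetilde O(\log^{5/3}n)$ bound of [Ghaffari, Grunau, FOCS'24].
\end{abstract}

\tableofcontents

\section{Introduction}

We consider a synchronous network, modeled as a graph $G$ with $n$ nodes and maximum degree $\Delta$. Nodes have distinct $O(\log n)$-bit identifiers, know $n$ and $\Delta$, and exchange one message with each neighbor per round. Messages are unbounded in the \local model and have $O(\log n)$ bits in the \congest model. Local computation is free in both. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $n^{-c}$, for any desired constant $c$.

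In a \emph{distance-2 coloring}, nodes within two hops of each other must receive different colors. The greedy algorithm needs at most $\Delta^2+1$ colors. In \local, this is just an instance of ordinary coloring on the square graph $G^2$. In \congest, a node has up to $\Delta^2$ conflicts but only $\Delta$ links through which to hear about them, which makes the problem a basic test of how much bandwidth symmetry breaking requires.

Flin, Halld\'orsson and Nolin \cite{FHN23} solved it in $O(\log^6\log n)$ rounds, and then in $O(\log^4\log n)$ rounds \cite{FHN24}. When $\Delta$ exceeds a large enough $\poly\log n$, they achieve $O(\log^*n)$ rounds \cite{FHN25}. The remaining cost thus lies in low-degree graphs. There, two further barriers stand behind the $O(\log^4\log n)$ bound: ordinary $\Delta+1$-coloring is only known to be solvable in $O(\log^3\log n)$ rounds of \congest and $\widetilde O(\log^{5/3}\log n)$ rounds of \local.

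\paragraph{Our Contribution.}
We go below all three bounds.

\begin{theorem}\label{thm:d2}
A distance-2 coloring with $\Delta^2+1$ colors can be computed w.h.p.\ in
\[ (\log\log n)^{3/2}\cdot 2^{O(\sqrt{\log\log\log n})} = (\log\log n)^{3/2+o(1)} \]
rounds of \congest. The same bound holds for $\Delta+1$-coloring $G$ itself.
\end{theorem}

This requires progress on deterministic coloring, regardless of bandwidth. In \emph{$\deg+1$-list-coloring}, each node $v$ must pick its color from a given list of $\deg(v)+1$ colors.

\begin{theorem}\label{thm:local}
In \local, $\deg+1$-list-coloring can be solved deterministically in
\[ \text{(a) } \log\Delta\cdot 2^{O(\sqrt{\log\log\Delta})}\cdot\log n \text{ rounds,}\qquad\text{and in}\qquad \text{(b) } \log^{3/2}n\cdot 2^{O(\sqrt{\log\log n})} \text{ rounds.} \]
\end{theorem}

\subsection{Related Work}

Fast randomized coloring algorithms rely on \emph{shattering} \cite{BEPS16}: random trials leave small uncolored components, on which a deterministic algorithm is run. Ghaffari and Kuhn \cite{GK21} gave such an algorithm with complexity $O(\log^2\Delta\log n)$, by gradually rounding a fractional coloring. Ghaffari and Grunau \cite{GG23,GG24} combined local rounding with low-diameter clusterings and reached $\widetilde O(\log^{5/3}n)$ rounds of \local. Together with \cite{HNT22} and \cite{CLP20} respectively, these give the two randomized bounds quoted above. The recent paper of Fuchs and Kuhn \cite{FK26}, which solves $\Delta+1$-coloring in $O(\sqrt\Delta+\log^*n)$ rounds, lists them as the state of the art. Ghaffari, Halld\'orsson, Maus and Nolin \cite{GHMN26} identified and repaired gaps in several standard shattering arguments. We prove the shattering statement that we need from scratch.

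Distance-2 coloring in \congest was first solved in $\poly\log n$ rounds in \cite{HKM20}, and in $O(\log\Delta)+\poly\log\log n$ rounds in \cite{HKMN20}. From the subsequent work \cite{FHN23,FHN24,FHN25}, we use the result for high degrees.

\begin{proposition}[{\cite[Section 1.2]{FHN25}}]\label{prop:high}
Let $H$ be $G$ or $G^2$, and let its maximum degree $\Delta_H$ be known to all nodes. If $\Delta_H\ge C\log^{21}n$ for a large enough constant $C$, then $H$ can be colored with $\Delta_H+1$ colors in $O(\log^*n)$ rounds of \congest on $G$, w.h.p.
\end{proposition}

\paragraph{Open Problems.}
We do not determine the complexity of the problem. The best lower bound remains $\Omega(\log^*n)$ \cite{Linial92,Naor91}. The next natural target is $(\log\log n)^{1+o(1)}$, which we do not reach: we halve the number of uncolored nodes $\Theta(\log\log n)$ times, and we do not know how to overlap these halvings. Our rounding exploits the order on colors, and we do not know if it extends to maximal independent sets. List coloring at distance two, raised in \cite{FHN23}, is not addressed here.

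\subsection{Our Techniques in a Nutshell}

\paragraph{Rounding in a Pipeline.}
Suppose that all nodes have the same $2^m$ colors and fix their colors one bit at a time, as in \cite{BKM20,GK21}. If $1/\eps$ rounds are spent on a bit, an $\eps$ fraction of the edges have endpoints that decide simultaneously, and the expected number of conflicts can grow by a factor $1+\eps$. One takes $\eps=1/m$ and pays $m^2$ rounds in total.

Our starting point is that simultaneous decisions are harmless when they concern \emph{different} bits. If $u$ is ahead of $v$, then $v$ already knows the bit of $u$ that it competes with. We therefore delay the nodes by different amounts, so that only edges with nearly equal delays suffer a loss. Delays add to the running time instead of multiplying it. Applying this recursively gives $m^{1+o(1)}$ rounds.

\paragraph{Arbitrary Lists.}
When lists differ, the moves of $u$ do matter to $v$, as they may lead toward a region where $v$ has many colors. To neutralize them, $u$ advances many copies of itself and selects one only at the end of a block of bits. Learning where $v$ went reveals little about a typical copy of $u$. For the analysis, we sort the lists, so that the colors shared by two nodes form a monotone chain in a grid.

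\paragraph{Clusters With Small Messages.}
Following \cite{GG23,GG24}, we cluster each component so that every node sees few clusters. The clusters then shorten the lists, which makes rounding cheaper. The obstacle in \congest is that identifiers are as long as a whole message. We shatter down to components of $O(\log n/\log\log n)$ nodes, in which a list fits into one message, and we show that the clustering tolerates short random names even though some of them collide.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} defines relay networks and the basic rounding step, and Section~\ref{sec:overview} outlines the algorithm. Section~\ref{sec:small} colors small components with unbounded messages and derives both theorems. The proofs of the pipelined rounding and of the shattering lemma follow in Sections~\ref{sec:pipeline} and~\ref{sec:shatter}. Section~\ref{sec:congestion} brings the bandwidth down to $O(\log n)$.

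\section{Preliminaries \& Definitions}\label{sec:prelim}

Logarithms are in base two and $[k]=\{1,\dots,k\}$. Asymptotic parameters are assumed to exceed a suitable constant. Colors are totally ordered and lists are kept sorted.

\subsection{Relay Networks}
We use the relay model mentioned in \cite{FHN24}. A \emph{relay network} is a bipartite communication graph between \emph{terminals} and \emph{relays}. For terminals $u\ne v$, let $\mu(u,v)$ be their number of common relays. The \emph{conflict graph} $H$ has an edge $uv$ whenever $\mu(u,v)>0$, and the \emph{pseudo-degree} of $v$ is $\sum_{u\ne v}\mu(u,v)$. The words \emph{neighbor} and \emph{degree} refer to $H$, while $\dist$ is the distance in the relay network. Relays that initially have fewer than two terminals are discarded.

To color $G$, make each node a terminal and put a relay on each edge. Then $H=G$ and pseudo-degrees are at most $\Delta$. To color $G^2$, add for each node $w$ a relay linked to all of $N_G(w)$. Then $H=G^2$ and pseudo-degrees are at most $\Delta+\Delta(\Delta-1)=\Delta^2$. In both cases an edge of $G$ carries $O(1)$ links, so $G$ simulates the relay network with constant overhead.

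\subsection{The Rounding Step}
Consider a set of \emph{agents} with $b$-bit labels, each of which must pick an outcome in a finite set $\Omega$. The \emph{cost} is a sum of terms, each depending on the outcome of one agent or on the outcomes of two agents with distinct labels. A \emph{coupling} is a distribution on $\Omega^2$ whose two marginals are uniform. Let $\calQ_\eps(\Omega)$ be the set of all mixtures $(1-\eps)P_0+\eps Q$, where $P_0$ is uniform on $\Omega^2$ and $Q$ is a coupling. The \emph{value} of a two-agent term $\Phi$ is
\[ \val_\eps(\Phi)=\max_{P\in\calQ_\eps(\Omega)}\Exp_P[\Phi] , \]
and the value of a one-agent term is its mean.

In an \emph{exchange}, each agent announces a label or an outcome, and then learns a sum of vectors. There is one vector for each term involving the agent, determined by that term and by the announcements of its agents so far. The next lemma is the rounding step of \cite{GK21}, based on weighted defective colorings \cite{Kuhn09,KS18}. We state it through couplings because it will be essential that the marginals are exactly uniform.

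\begin{lemma}[Rounding Step]\label{lem:step}
In $O(\eps^{-3}(\log\log b)^2)$ exchanges, the agents deterministically find outcomes whose cost is at most the sum of the values of the terms. If $b\ge\log(1/\eps)$, the vectors have $O(b/\eps+|\Omega|)$ entries. If each sum is learned with an error of at most $\xi$ per entry, the bound on the cost increases by $O(\xi)$ per agent.
\end{lemma}

\begin{proof}
Give each two-agent term $\Phi$ the weight $\max_Q\Exp_Q[\Phi]-\Exp_{P_0}[\Phi]\ge0$, where $Q$ ranges over all couplings. Let $W$ be the total weight. The sum of the values is the expected cost of independent uniform outcomes, plus $\eps W$.

We first shrink the labels. View a label as a polynomial of degree less than $b$ over a prime field of size between $6b/\eps$ and $12b/\eps$. Each agent picks the point $z$ minimizing the weight of its terms whose two polynomials are distinct but agree at $z$. This is at most an $\eps/6$ fraction of the weight of its terms. Its new label consists of $z$ and the value of its polynomial at $z$. The terms whose labels become equal have total weight at most $\eps W/3$. After three such reductions, there are $O(\eps^{-3}(\log\log b)^2)$ possible labels, and the terms with equal labels weigh at most $\eps W$.

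Let $\Phi$ be a term with equal labels. By linear programming duality for the transportation problem, there are functions $g,g'$ on $\Omega$ such that $\Phi(x,y)\le g(x)+g'(y)$ for all $x,y$, and $\Exp[g]+\Exp[g']=\max_Q\Exp_Q[\Phi]$. Replace $\Phi$ by $g+g'$, for a canonical choice of $g,g'$. Altogether, this raises the expected cost by at most $\eps W$. Now go through the labels in order. The agents with the current label pick the outcomes that minimize the conditional expectation of the modified cost. No term involves two of them, so this expectation never increases.

Finally, each agent makes four choices, each by minimizing over the entries of a sum. This gives the claim about errors.
\end{proof}

\section{Detailed Overview of the Full Algorithm}\label{sec:overview}

By Proposition~\ref{prop:high}, it suffices to color with $\Lambda+1$ colors a relay network with at most $n$ terminals whose pseudo-degrees are at most $\Lambda\le\poly\log n$. In this setting we let
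\[ \ell=\lceil\log\log n\rceil \qquad\text{and}\qquad N=\lceil(\log n)/\ell\,\rceil\le 2^\ell . \]

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{High-Level Algorithm}
\begin{enumerate}\itemsep0pt
\item Try random colors $O(\ell)$ times. \hfill (Section~\ref{sec:shatter})
\item Identify the uncolored neighbors and learn a list of free colors. \hfill (Section~\ref{sec:identify})
\item For each epoch $t=0,1,\dots,\ell$:
\begin{enumerate}\itemsep0pt
\item update the clustering; \hfill (Sections~\ref{sec:cluster} and~\ref{sec:epochs})
\item $O(1)$ times, shorten the lists and round. \hfill (Sections~\ref{sec:shorten} and~\ref{sec:pipeline})
\end{enumerate}
\end{enumerate}
\end{minipage}}
\end{center}

\paragraph{Steps 1 \& 2: Shattering.}
Components of size $\poly\log n$ would be too large for our purposes. We want one message to hold $\ell$ bits about every terminal of a component.

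\begin{lemma}[Shattering]\label{lem:shatter}
In $O(\ell)$ rounds of \congest, we compute a proper partial coloring with colors in $[\Lambda+1]$ such that, w.h.p., every connected set of uncolored terminals in $H$ has size less than $N$.
\end{lemma}

\paragraph{Step 3: Coloring Small Components.}
Each epoch halves a bound on the number of uncolored terminals per component. Clusters of radius $O(\sqrt\ell)$ reduce the lists and the degrees to $d=2^{O(\sqrt\ell)}$. The following lemma, which is the heart of the paper, then colors a constant fraction of the terminals in $\ell^{1/2+o(1)}$ rounds.

\begin{lemma}[Pipelined Rounding]\label{lem:round}
Consider a graph of maximum degree at most $d$ in which adjacent nodes have distinct labels of $O(d)$ bits. Each node $v$ has a list $L_v$ whose size is a power of two, with $|L_v|\le d$ and $\deg(v)\le28|L_v|$. A deterministic algorithm properly colors a constant fraction of the nodes of each component from their lists, in $\log d\cdot2^{O(\sqrt{\log\log d})}$ rounds. Each node broadcasts its list once, and otherwise broadcasts $\poly(d)$ bits per round.
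\end{lemma}

\section{Coloring Small Components}\label{sec:small}

In this section messages are unbounded and $\ell$ is an arbitrary parameter.

\begin{proposition}\label{prop:small}
Suppose that each component of a relay network has at most $2^\ell$ terminals, with distinct $O(\ell)$-bit identifiers. Then $\deg+1$-list-coloring of $H$ can be solved deterministically in $\ell^{3/2}\cdot2^{O(\sqrt{\log\ell})}$ rounds of \local.
\end{proposition}

Components do not interact, so we analyze a single one. Terminals keep taking part in the clustering after they are colored. We use the parameters
\[ \nu=1/\log\ell,\qquad U_0=2^\ell,\qquad U_{j+1}=U_j^{1/2+4\nu} . \]
Let $j^*$ be the first index with $U_{j^*}\le2^{\sqrt\ell}$. For $j\le\log\ell$ we have $\log U_j\le e^8\ell/2^j$, so $2^{j^*}=O(\sqrt\ell)$. Set
\[ r=5\cdot2^{j^*}=O(\sqrt\ell)\qquad\text{and}\qquad D=(r+1)2^{\lceil\sqrt\ell\rceil} . \]
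We repeatedly use that $2^{\nu\sqrt\ell}$ exceeds every fixed power of $\ell$.

\subsection{Clustering (with extra bandwidth)}\label{sec:cluster}

The clustering is that of Ghaffari and Grunau \cite{GG24}, who compute the head starts of \cite{MPX13} bit by bit. Lemmas~\ref{lem:partition} and~\ref{lem:sample} are variants of their statements. We give proofs in a form that Section~\ref{sec:congestion} can implement with small messages.

A \emph{head start function} $h$ assigns a nonnegative integer to each terminal. For a node $w$ of the relay network and an integer $0\le\rho\le r$, let $F_h(w,\rho)$ be the set of terminals that maximize $h$ among the terminals within distance $\rho$ of $w$. A terminal $v$ is \emph{$U$-light} for $h$ if $|F_h(v,\rho)|\le U$ for all $\rho\le r$.

\begin{lemma}\label{lem:partition}
Given $h$ with values below $2^{j^*}$, in $O(r)$ rounds of \congest we partition the network into clusters, each spanned by a tree of depth at most $r$. If $v$ is $U_{j^*}$-light, then $v$ and its neighbors lie in at most $D$ clusters.
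\end{lemma}

\begin{proof}
Each node $w$ joins the terminal $z$ that minimizes $\dist(w,z)-5h(z)$, with ties broken by identifier. The nodes on a shortest path from $w$ to $z$ also join $z$. A terminal is within distance $r-5$ of its center and a relay is within $r-4$, so $r$ rounds of Bellman--Ford suffice.

Let $u$ be $v$ or a neighbor of $v$, and let $z$ be its center. Then $\rho=\dist(v,z)\le r$. If some terminal $z'$ within distance $\rho$ of $v$ had $h(z')>h(z)$, then $u$ would prefer $z'$, since $\dist(u,z')\le\dist(u,z)+4$. Hence $z\in F_h(v,\rho)$, which leaves at most $(r+1)U_{j^*}\le D$ possible centers.
\end{proof}

\begin{lemma}[Sampling Centers]\label{lem:sample}
Let $2^{\sqrt\ell}\le U\le2^\ell$, let $h$ be a head start function, and let $Q$ be a set of terminals. In $r\log U\cdot\poly\log\ell$ rounds we compute a set $S$ of terminals such that at most $U^{-\nu}|Q|$ terminals of $Q$ are $U$-light for $h$ but not $U^{1/2+4\nu}$-light for $h'=2h+\mathbf 1_S$.
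\end{lemma}

\begin{proof}
The set $F_{h'}(v,\rho)$ equals $F_h(v,\rho)\cap S$ if this is nonempty, and $F_h(v,\rho)$ otherwise. Let $B=\lceil U^{1/2+3\nu}\rceil$. We need the following setup, which takes $O(r)$ rounds of \local.
\begin{itemize}\itemsep0pt
\item[(S1)] Some pairs $c=(v,\rho)$ with $v\in Q$ and $\rho\le r$ are \emph{clients}. Write $F_c=F_h(v,\rho)$. Every such pair with $|F_c|\le U$ is a client, and every client has $|F_c|=O(U)$.
\item[(S2)] Each terminal $z$ knows an upper bound $w_z$, tight up to a constant factor, on the number of clients $c$ with $z\in F_c$.
\item[(S3)] Terminals have \emph{names}. Some clients are \emph{rich}, including all those with $|F_c|>U^{1/2+4\nu}$. A rich client has a set $R_c\subseteq F_c$ of $B$ terminals with distinct names.
\end{itemize}
Each terminal $z$ holds a number $x_z$, initially $U^{-1/2}$, and is \emph{frozen} once $x_z\ge1$. In each of $T=50\lceil\log U\rceil$ steps, every unfrozen $z$ picks a sign $\sigma_z=\pm1$ and multiplies $x_z$ by $1+\sigma_z/2$. In the end, $S$ is the set of frozen terminals.

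For a rich client $c$, let $X_c=\sum_{z\in R_c}x_z$, and let $Y_c$ be the sum of $\sqrt{x_z}$ over the unfrozen $z\in R_c$. With $\eps=\nu/100$, the potential after $t$ steps is
\[ \Phi_t=\sum_{c\text{ rich}}\left(\frac{U^{3\nu}}{X_c+1/\eps}+\frac{Y_c}{0.97^t\,U}\right)+U^{-1/2}\sum_z w_zx_z . \]
There are at most $(r+1)|Q|$ clients, so $\Phi_0=O(r|Q|)$.

Consider one step. The second and third parts of the new potential are sums of one-agent terms. Their means do not exceed their current values, as $(\sqrt{1/2}+\sqrt{3/2})/2<0.97$. The first term of $c$ is multiplied by
\[ \frac1{1+Z}\le1-Z+2Z^2,\qquad\text{where } Z=\sum_{z\in R_c\text{ unfrozen}}\frac{\sigma_zx_z}{2(X_c+1/\eps)}\in[-\tfrac12,\tfrac12] . \]
The diagonal part of $Z^2$ is at most $X_c/(4(X_c+1/\eps)^2)\le\eps/16$. The rest consists of terms $\sigma_z\sigma_{z'}$, each of value $\eps$, with nonnegative coefficients that sum to at most $1/4$. We choose the signs by Lemma~\ref{lem:step}, with names as labels, and get $\Phi_{t+1}\le(1+\eps)\Phi_t$. This takes $\poly\log\ell$ exchanges of $O(r)$ rounds each. In the end,
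\begin{equation}\label{eq:potential}
\Phi_T=O(r|Q|U^{\nu}) .
\end{equation}

Suppose $c$ is rich and $R_c\cap S=\emptyset$, so that $X_c\le Y_c$. If $Y_c\ge1$, its second term is at least $U$, because $0.97^{50}<1/4$. Otherwise its first term is at least $\eps U^{3\nu}/2$. Hence there are $O(r|Q|U^{-2\nu}/\eps)$ such clients. Moreover, $\sum_c|F_c\cap S|\le\sum_zw_zx_z\le U^{1/2}\Phi_T$, so $O(r|Q|U^{-3\nu})$ clients have $|F_c\cap S|>U^{1/2+4\nu}$. These two kinds of clients number at most $U^{-\nu}|Q|$ together. Every other client $(v,\rho)$ has $|F_{h'}(v,\rho)|\le U^{1/2+4\nu}$.
\end{proof}

\subsection{Shortening Lists (with extra bandwidth)}\label{sec:shorten}

Given a clustering, a terminal is \emph{active} if it is uncolored and, together with its neighbors, lies in at most $D$ clusters. Let $M=2^{O(\sqrt\ell)}$ be the least power of two with $M\ge D^4$. As in \cite{GG23}, we let the clusters perform the first part of the rounding.

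\begin{lemma}[Shortening]\label{lem:shorten}
Suppose each active terminal $v$ has a list $L_v$ whose size is a power of two, with $|L_v|\le 2^\ell$, and has at most $2|L_v|$ active neighbors. In $O(r\log\ell)$ rounds, each finds a sublist $L'_v$ of size $\min(M,|L_v|)$ such that, for at least half of the active $v$, at most $28|L'_v|$ active neighbors $u$ have $L'_u\cap L'_v\ne\emptyset$.
\end{lemma}

\begin{proof}
We ignore inactive terminals and let $a$ be the number of active ones. Cut each list $A$ into consecutive \emph{pieces} of size $\min(M,|A|)$. For lists $A$ and $B$, with independent uniformly random pieces $A'$ and $B'$, let
\[ \phi(A,B)=\Pr(A'\cap B'\ne\emptyset)\cdot\left(\frac1{|A'|}+\frac1{|B'|}\right)\le\frac2{|A|}+\frac2{|B|} . \]
The inequality is clear if $|A|\le M$ or $|B|\le M$. Otherwise it holds because the lists are sorted, so that at most $|A|/M+|B|/M$ pairs of pieces intersect. Let $\Psi=\sum_{uv}\phi(L_u,L_v)$, where the sum is over edges and $L_v$ denotes the current list. Initially $\Psi\le4a$. When all lists are single pieces, $\Psi=\sum_vd'_v/|L'_v|$, where $d'_v$ counts the neighbors whose lists meet $L'_v$. By Markov's inequality, it suffices to end with $\Psi\le14a$.

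We lower a bound $s$ on the list sizes in stages, from $2^\ell$ to $M$. A stage replaces $s$ by $s'=\max(M,2^{\lceil0.9\log s\rceil})$. There are $O(\log\ell)$ stages, and we let $\delta$ be the inverse of their number. We show that a stage turns $\Psi$ into at most $(1+\delta)\Psi+\delta a$, so that in the end $\Psi\le5ea\le14a$.

Let $g=s/s'\le s'^{1/9}$. Call $v$ \emph{big} if $|L_v|>s'$. A big $v$ cuts its list into consecutive segments of size $s'$. Their number divides $g$, and for $i\in\mathbb Z_g$ we write $L_v[i]$ for the $i$-th segment, counted cyclically. Each cluster $K$ chooses an offset $o_u\in\mathbb Z_g$ for each of its big terminals. Let $K_v$ be the set of big neighbors of $v$ in $K$. The offsets are \emph{balanced} if, for all big $v$ and all $i,\sigma\in\mathbb Z_g$,
\begin{equation}\label{eq:balanced}
\sum_{u\in K_v}\phi(L_u[o_u+\sigma],L_v[i])\le(1+\delta)\sum_{u\in K_v}\phi(L_u,L_v[i])+\frac\delta D .
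\end{equation}
For independent uniform offsets, the terms on the left are independent and lie in $[0,4/s']$, and their means are the terms of the sum on the right. By Lemma~\ref{lem:chernoff} and $s'\ge D^4$, such offsets fail to be balanced with probability at most
\begin{equation}\label{eq:unbalanced}
2^\ell g^2\exp\left(-\frac{\delta^2s'}{12D}\right)\le\exp(-s'^{2/3}) .
\end{equation}
So balanced offsets exist, and the cluster finds some in $O(r)$ rounds. Next, for big $v$ let
\[ \kappa_v(i)=\frac{1+\delta}2\sum_{u\text{ big}}\phi(L_u,L_v[i])+\sum_{u\text{ not big}}\phi(L_u,L_v[i]) , \]
where $u$ ranges over the neighbors of $v$. Each cluster picks the $\sigma$ that minimizes the sum of $\kappa_v(o_v+\sigma)$ over its big terminals. Each of them then keeps the segment of index $i_v=o_v+\sigma$.

Charge each edge between big terminals half to each endpoint $v$, and apply \eqref{eq:balanced} with $i=i_v$ to the at most $D$ clusters with $K_v\neq\emptyset$. The edges with a big endpoint then contribute at most $\sum_v\kappa_v(i_v)+\delta a$ to the new $\Psi$. By the choice of $\sigma$, the sum $\sum_v\kappa_v(i_v)$ is at most its mean over uniform indices. That mean is at most $1+\delta$ times the old contribution of these edges. The other edges are unchanged.
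\end{proof}

\subsection{The Epochs}\label{sec:epochs}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Colors adopted by neighbors are removed from the lists, so an uncolored terminal always has more colors than uncolored neighbors.

An \emph{iteration} works as follows. Each active terminal, with $k$ uncolored neighbors, sets aside $2^{\lfloor\log(k+1)\rfloor}$ of its colors, and we apply Lemma~\ref{lem:shorten} to these lists. We keep the terminals that satisfy its conclusion, and the edges between them whose sublists intersect. To this graph we apply Lemma~\ref{lem:round} with $d=28M$. An iteration thus properly colors a constant fraction of the active terminals in $\sqrt\ell\cdot2^{O(\sqrt{\log\ell})}$ rounds.

We maintain head start functions $h_0=0,h_1,\dots,h_{j^*}$ on the schedule of \cite{GG24}. For $j<j^*$, let $\tau_j$ be the largest power of two not exceeding $(\nu/2)\log U_j$. At the start of epoch $t$, we go through the indices $j$ with $\tau_j\mid t$ in increasing order. For each, we recompute $h_{j+1}$ from $h_j$ by Lemma~\ref{lem:sample}, with $U=U_j$ and with $Q$ the set of uncolored terminals. As $\tau_{j+1}\mid\tau_j$, whenever a function is recomputed, so are all later ones. If $h_{j^*}$ was recomputed, we rebuild the clusters by Lemma~\ref{lem:partition}. We then run $O(1)$ iterations, enough to color three quarters of the active terminals.

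We claim that at most $2^{\ell-t}$ terminals are uncolored when epoch $t$ starts. Assume this holds up to epoch $t$. All terminals are $U_0$-light for $h_0$. So an uncolored terminal that is not active was, for some $j$, an exception in the latest computation of $h_{j+1}$. That computation is less than $\tau_j$ epochs old, so it had at most $2^{\ell-t+\tau_j}U_j^{-\nu}\le2^{\ell-t}2^{-\nu\sqrt\ell/2}$ exceptions. Summed over $j$, this is at most $2^{\ell-t}/4$. At most $2^{\ell-t}/4$ active terminals stay uncolored, which proves the claim for $t+1$. After epoch $\ell$, every terminal is colored.

The function $h_{j+1}$ is computed $O(\ell/\tau_j)$ times, which takes $r\ell\poly\log\ell$ rounds in total. There are $O(\log\ell)$ values of $j$, and there are $O(\ell)$ iterations. The stated bound follows. We note for later that the clusters are rebuilt only $O(\sqrt\ell\log\ell)$ times.
\end{proof}

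\subsection{Proofs of Theorems~\ref{thm:d2} and~\ref{thm:local}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For (a), compute labels of $O(\log\Delta)$ bits in $O(\log^*n)$ rounds \cite{Linial92}. Then apply Lemma~\ref{lem:round} with $d=\Delta+1$ to the uncolored nodes $O(\log n)$ times, each time setting aside a power-of-two number of colors as above. For (b), apply Proposition~\ref{prop:small} with $\ell=\lceil\log n\rceil$ and one relay per edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:d2}]
Suppose first that $\Delta\ge C'\log^{21}n$ for a large constant $C'$. At distance one, Proposition~\ref{prop:high} applies directly. At distance two, the nodes act as if the network had one more component, namely a tree whose root has $\Delta$ children with $\Delta-1$ children each. The square of the padded graph has maximum degree exactly $\Delta^2$, and the graph has $O(n^2)$ nodes, so Proposition~\ref{prop:high} applies again.

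Otherwise, use the relay network of Section~\ref{sec:prelim} with $\Lambda=\Delta$ or $\Lambda=\Delta^2$. Apply Lemma~\ref{lem:shatter}, and then run the algorithm of Proposition~\ref{prop:small} as implemented in Proposition~\ref{prop:congest}. With $\ell=\lceil\log\log n\rceil$, this takes $\ell^{3/2}\cdot2^{O(\sqrt{\log\ell})}$ rounds.
\end{proof}

\section{Rounding in a Pipeline}\label{sec:pipeline}

We now prove Lemma~\ref{lem:round}. We first reduce it to a question about a random experiment with only two participants.

\subsection{Realizable Couplings}

\begin{definition}
A set $\calP$ of couplings on $\Omega^2$ is \emph{realizable in $T$ rounds} if the following holds. Given a function $\Phi_{uv}:\Omega^2\to\mathbb R$ for each edge, known to both endpoints, the nodes can in $T$ rounds choose and announce outcomes $\omega_v$ such that, in each component,
\[ \sum_{uv}\Phi_{uv}(\omega_u,\omega_v)\le\sum_{uv}\sup_{P\in\calP}\Exp_P[\Phi_{uv}] . \]
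\end{definition}

By Lemma~\ref{lem:step}, $\calQ_\eps(\Omega)$ is realizable in $O(\eps^{-3}(\log\log d)^2)$ rounds. Each node knows its own terms, so only the announcements are sent.

The \emph{concatenation} of $\calP$ and $\calP'$ consists of the laws of the following experiments. Draw a first pair from a member of $\calP$, and then a second pair from a member of $\calP'$ that may depend on the first pair. Each side's second outcome is uniform given the past, so these laws are again couplings.

\begin{fact}\label{fact:concat}
If $\calP$ and $\calP'$ are realizable in $T$ and $T'$ rounds, their concatenation is realizable in $T+T'$ rounds.
\end{fact}

\begin{proof}
For each edge and each first pair, take the supremum over $\calP'$ of the expected cost. Realize $\calP$ for these functions. Then realize $\calP'$ for the original costs, with the first outcomes fixed.
\end{proof}

A node may also replace its outcome by a fixed function of it, at no cost in rounds. All the sets that we build are invariant under swapping the two sides.

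\subsection{The Blocks}
Let $J=\lceil\sqrt{\log\log d}\,\rceil$ and
\[ s=2^J,\qquad k=2000s,\qquad\delta=\frac1{3s},\qquad\eta=\frac1{500s^2},\qquad\gamma=\frac1{4J},\qquad\lambda=(36/\eta)^{1/\gamma} . \]
Let $m_0=\lceil\gamma^{-1}\log(1/\eta)\rceil$ and $m_j=s^jm_0$, and let $R$ be the least power of two with $R\ge m_J(8\lambda/\eta)^2$. Then $m_0$ and $\log R$ are $O(J^2)$, while $m_J\ge2^{J^2}\ge\log d$.

The outcomes below are tuples of bit strings, which we call \emph{tokens}. The \emph{slow block} with $t$ tokens of length $m$ is the concatenation of $m$ copies of $\calQ_\eps(\{0,1\}^t)$, with $\eps=\eta/(40m)$. Each copy appends one bit to each token. Fix one token on each side. In each step, their two new bits take any given value with probability at most $(1+\eps)/4$. So the two tokens take any given pair of values with probability at most $(1+\eta/20)4^{-m}$. For $m=O(J^2)$, the slow block is realizable in $2^{O(J)}$ rounds, whatever $t$ is.

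We define sets $\calP_j(t)$ of couplings on $t$ tokens of length $m_j$. The set $\calP_0(t)$ is the slow block. The set $\calP_{j+1}(t)$ is obtained by concatenating three phases.
\begin{enumerate}
\item \emph{Delay.} Each side draws $\beta\in[k]$, using $\calQ_{1/k}([k])$.
\item \emph{Pipeline.} There are $s+k-1$ steps, each using $\calP_j(tR)$. A side \emph{moves} in steps $\beta,\dots,\beta+s-1$ and discards its outcomes in the other steps. Concatenating the outcomes of its moves gives $tR$ strings of length $m_{j+1}$, which it regards as $R$ \emph{copies} of each of its $t$ tokens.
\item \emph{Selection.} A slow block with $t$ tokens of length $\log R$ selects one copy of each token. The selected copies are the outcome.
\end{enumerate}
On each side, the $tR$ strings are independent and uniform, and the selection is independent of them. So the members of $\calP_{j+1}(t)$ are couplings.

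By Fact~\ref{fact:concat}, $\calP_j(t)$ is realizable in $T_j$ rounds, where $T_0=2^{O(J)}$ and $T_{j+1}\le2001s\,T_j+2^{O(J)}$. Hence
\begin{equation}\label{eq:time}
T_J=2^{J^2+O(J)}=\log d\cdot2^{O(\sqrt{\log\log d})} .
\end{equation}
Realizing $\calP_J(1)$ involves at most $R^J=2^{O(J^3)}\le\poly(d)$ tokens at a time, so announcements have $\poly(d)$ bits.

\subsection{Chains and Their Weights}
We identify a bit string with a half-open dyadic interval of $[0,1)$. A pair of strings is then a rectangle in the unit square $\square=[0,1)^2$. A \emph{chain} is a set $\Gamma\subseteq\square$ in which any two points are comparable coordinatewise.

Fix a chain $\Gamma$. For a rectangle $c$ of width $w$ and height $h$, let $A_c\le w$ and $B_c\le h$ be the diameters of the projections of $\Gamma\cap c$ on the horizontal and vertical axes (zero if $\Gamma\cap c$ is empty). For $0<\theta<1$, the \emph{weight} of $c$ is
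\[ W_\theta(c)=\min\left(A_c^\theta h^{1-\theta},\ w^\theta B_c^{1-\theta}\right) . \]
This definition is unchanged if we swap the two axes and replace $\theta$ by $1-\theta$.

\begin{lemma}\label{lem:weights}
\textup{(a)} If $c$ is cut into a $p\times q$ grid of equal cells $c'$, then $\sum_{c'}W_\theta(c')\le3W_\theta(c)$.

\textup{(b)} If $\gamma<\theta<1-\gamma$ and $W_\theta(c)>0$, then
\[ W_\theta(c)\le(w/B_c)^\gamma\,W_{\theta-\gamma}(c)\qquad\text{and}\qquad W_\theta(c)\le(h/A_c)^\gamma\,W_{\theta+\gamma}(c) . \]
\end{lemma}

\begin{proof}
(a) By scaling and symmetry, it suffices to take $c=\square$ and to bound the sum by $3B_\square^{1-\theta}$. The parts of $\Gamma$ in distinct cells follow one another along the chain, and so do the parts in distinct columns. Hence, along either axis, the diameters of such parts sum to at most the diameter of their union.

Suppose that within column $i$, of width $1/p$, the chain has vertical diameter $B_i$ and meets $n_i$ cells. If $n_i\le2$, the column contributes at most $2p^{-\theta}B_i^{1-\theta}$. If $n_i\ge3$, then $B_i\ge(n_i-2)/q\ge n_i/(3q)$. By concavity, the column then contributes at most
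\[ q^{-(1-\theta)}\sum_{c'}A_{c'}^\theta\le(n_i/q)^{1-\theta}p^{-\theta}\le3p^{-\theta}B_i^{1-\theta} . \]
By concavity again, $\sum_{i=1}^pp^{-\theta}B_i^{1-\theta}\le B_\square^{1-\theta}$.

(b) Multiplying the two expressions in $W_{\theta-\gamma}(c)$ by $(w/B_c)^\gamma$ gives $A_c^\theta h^{1-\theta}\big(\frac{wh}{A_cB_c}\big)^\gamma$ and $w^\theta B_c^{1-\theta}$. Both are at least $W_\theta(c)$. The second inequality is symmetric.
\end{proof}

\subsection{Analysis of the Pipeline}
Take a member of $\calP_j(t)$ and one token on each side. Together they define a random cell of the $2^{m_j}\times2^{m_j}$ grid. Its \emph{density} is $f(c)=\Pr(c)/\area(c)$, which would be identically $1$ if the sides were independent. The \emph{excess} of $f$ is
\[ \exc_\theta(f)=\sum_c(f(c)-1)^+\,W_\theta(c) . \]
It is a convex function of $f$. Let $\Theta_j=[1/4+j\gamma,\,3/4-j\gamma]$, so that $\Theta_J=\{1/2\}$.

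\begin{lemma}\label{lem:excess}
Let $0\le j\le J$, and let $f$ be the density of a pair of tokens under a member of $\calP_j(t)$. For every chain and every $\theta\in\Theta_j$,
\begin{enumerate}\itemsep0pt
\item[\textup{(i)}] $\exc_\theta(f)\le\delta\,W_\theta(\square)$, and
\item[\textup{(ii)}] if $W_\theta(\square)\le2^{-m_j}$, then $\exc_\theta(f)\le\eta\,W_\theta(\square)$.
\end{enumerate}
\end{lemma}

Part (ii) covers the case where one side is far ahead of the other, since the chain then looks almost horizontal or almost vertical inside the current rectangle.

\begin{proof}
For $j=0$ we have $f\le1+\eta/20$, and both claims follow from Lemma~\ref{lem:weights}(a). Assume the lemma for $j$, and consider $j+1$. Write $m=m_j$ and $q=2^{m_{j+1}}$. Fix a chain and $\theta\in\Theta_{j+1}$, and let $W=W_\theta(\square)$ and $B=B_\square$. By symmetry we may assume $W=B^{1-\theta}$. We may also assume $B>0$, as otherwise all weights vanish. Note that $\theta\pm\gamma\in\Theta_j$, and that $W_{\theta'}(\square)\le B^{1-\theta'}$ for every $\theta'$.

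\paragraph{One pair of copies.}
Fix one copy of each of the two tokens, and condition on the delays $\beta$ and $\beta'$ of the horizontal and vertical sides. Let $c_\tau$ be the rectangle given by the two copies after step $\tau$ of the pipeline, with $c_0=\square$. A step is \emph{joint} if both sides move. There are at most $s$ joint steps.

Let $\theta'\in\Theta_j$ and $V_{\theta'}(c)=W_{\theta'}(c)/\area(c)$. Call a $w\times h$ rectangle $c$ \emph{thin} for $\theta'$ if $W_{\theta'}(c)\le2^{-m}w^{\theta'}h^{1-\theta'}$. This is the hypothesis of (ii) once $c$ is rescaled to the unit square. Let $\psi(c)=\eta$ if $c$ is thin, and $\psi(c)=\delta$ otherwise.

Fix a step $T$, and let $\varphi$ be a function on the grid of possible rectangles $c_T$, with $0\le\varphi\le V_{\theta'}$. For an earlier rectangle $c$, let $\bar\varphi(c)$ be the average of $\varphi$ over the cells in $c$. By Lemma~\ref{lem:weights}(a), $0\le\bar\varphi\le3V_{\theta'}$. Condition on everything before a step $\tau\le T$. If the step is not joint, then $\bar\varphi(c_\tau)$ has expectation $\bar\varphi(c_{\tau-1})$, because each side's outcome is uniform. If it is joint, then $c_\tau$ has, within $c_{\tau-1}$, a density $f'$ to which the induction hypothesis applies. The expected increase of $\bar\varphi$ is then
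\[ \sum_{c\subseteq c_{\tau-1}}(f'(c)-1)\frac{\area(c)}{\area(c_{\tau-1})}\bar\varphi(c)\le3\sum_{c\subseteq c_{\tau-1}}\frac{(f'(c)-1)^+W_{\theta'}(c)}{\area(c_{\tau-1})}\le3\psi(c_{\tau-1})V_{\theta'}(c_{\tau-1}) . \]
Summing over the steps,
\begin{equation}\label{eq:telescope}
\Exp[\varphi(c_T)]-\bar\varphi(\square)\le3\sum_{\tau\le T\text{ joint}}\Exp[\psi(c_{\tau-1})V_{\theta'}(c_{\tau-1})] .
\end{equation}
Take $\varphi=V_{\theta'}$, and use $\psi\le\delta$ and $\bar\varphi(\square)\le3W_{\theta'}(\square)$. Induction on $T$ gives, for all $T$ and all $\theta'\in\Theta_j$,
\begin{equation}\label{eq:crude}
\Exp[V_{\theta'}(c_T)]\le3(1+3\delta)^s\,W_{\theta'}(\square)\le9B^{1-\theta'} .
\end{equation}

\paragraph{Most delays keep the rectangles thin.}
At the start of every joint step, the rectangle has aspect ratio $w/h=2^{m(\beta-\beta')}$. Call the delays \emph{bad} if $|\log(Bw/h)|<5m$. At most $10$ values of $\beta-\beta'$ are bad, so the delays are bad with probability at most $10/k+1/k=11/k$.

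Suppose the delays are not bad, and let $\tau$ be a joint step. If $c=c_{\tau-1}$ is not thin for $\theta$, then $A_c>2^{-4m}w$ and $B_c>2^{-4m}h$, because $\theta\in[1/4,3/4]$. By Lemma~\ref{lem:weights}(b), such a rectangle satisfies
\[ V_\theta(c)\le(2^{4m}w/h)^\gamma\,V_{\theta-\gamma}(c)\qquad\text{and}\qquad V_\theta(c)\le(2^{4m}h/w)^\gamma\,V_{\theta+\gamma}(c) . \]
Applying \eqref{eq:crude} with $\theta'=\theta\mp\gamma$, we get
\[ \Exp\big[V_\theta(c)\,\mathbf 1(c\text{ not thin})\big]\le9W\cdot\min\left(\frac{2^{4m}Bw}h,\ \frac{2^{4m}h}{Bw}\right)^\gamma\le9W\,2^{-\gamma m}\le9\eta W . \]
Now apply \eqref{eq:telescope} at the last step, with $\theta'=\theta$. Let $\varphi$ equal $V_\theta$ on the cells whose conditional density exceeds $1$, and $0$ elsewhere. The left side is then the excess of this density. It is at most $27s(\eta+\delta\eta)W$ if the delays are not bad, and at most $27s\delta W=9W$ in any case.

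Let $\bar f$ be the average, over the $R^2$ pairs of copies, of their unconditional densities. By convexity,
\begin{equation}\label{eq:average}
\exc_\theta(\bar f)\le\left(27s\eta+9\eta+\frac{99}k\right)W\le\frac\delta2W .
\end{equation}
Also, \eqref{eq:crude} gives $\sum_c\bar f(c)W_{\theta'}(c)\le9B^{1-\theta'}$ for all $\theta'\in\Theta_j$.

\paragraph{Proof of (i).}
Given the first two phases, each pair of copies is selected with probability at most $(1+\eta/20)/R^2$. Hence $f\le(1+\eta/20)\bar f$, and
\begin{equation}\label{eq:select}
\exc_\theta(f)\le\exc_\theta(\bar f)+\frac\eta{20}\sum_c\bar f(c)W_\theta(c)\le\exc_\theta(\bar f)+\frac\eta2W .
\end{equation}
With \eqref{eq:average} and $\eta\le\delta$, this proves (i).

\paragraph{Proof of (ii).}
Here $B\le W\le1/q$, so the chain meets at most two rows of the $q\times q$ grid. By \eqref{eq:select}, it suffices to show $\exc_\theta(\bar f)\le\eta W/2$. Call a cell \emph{heavy} if $B_c>\lambda B/q$. By Lemma~\ref{lem:weights}(b), heavy cells contribute at most
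\[ (\lambda B)^{-\gamma}\sum_c\bar f(c)W_{\theta-\gamma}(c)\le9\lambda^{-\gamma}W=\eta W/4 . \]
Every other cell has $W_\theta(c)\le q^{-\theta}(\lambda B/q)^{1-\theta}\le\lambda W/q$.

Let $X_1,\dots,X_R$ and $Y_1,\dots,Y_R$ be the copies on the two sides. Fix a row $y$ and an index $i'$. The tuple $(X_1,\dots,X_R)$ is uniform, and the event $Y_{i'}=y$ has probability exactly $1/q$. Conditioned on this event, the tuple therefore has Kullback--Leibler divergence at most $\ln q$ from uniform. By subadditivity of entropy, the divergences of the individual $X_i$ sum to at most $\ln q$. By Pinsker's inequality and concavity, their total variation distances from uniform average at most $\sqrt{(\ln q)/(2R)}\le\sqrt{m_J/R}$.

The function $x\mapsto\bar f(x,y)/q$ is the average of these conditional laws over $i$ and $i'$. Therefore
\[ \frac1q\sum_x(\bar f(x,y)-1)^+\le\sqrt{m_J/R}\le\frac\eta{8\lambda} . \]
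Over the two rows, the cells that are not heavy contribute at most $\eta W/4$. This proves (ii).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}
Let $q=2^{m_J}\ge d$. Each node $v$ cuts $[0,1)$ into $|L_v|$ equal intervals and assigns its colors to them in increasing order. A token of length $m_J$ lies in one of these intervals, and thus names a color. We claim that for every edge $uv$, under every member of $\calP_J(1)$,
\begin{equation}\label{eq:conflict}
\Pr(\text{both tokens name the same color})\le8\big/\sqrt{|L_u||L_v|} .
\end{equation}
Let $f$ be the density. By Lemmas~\ref{lem:weights}(a) and~\ref{lem:excess}, every chain satisfies $\sum_cf(c)W_{1/2}(c)\le3+\delta\le4$.

Write $a=|L_u|$ and $b=|L_v|$. A shared color, of ranks $i$ and $i'$ counted from zero, corresponds to the rectangle $[\frac ia,\frac{i+1}a)\times[\frac{i'}b,\frac{i'+1}b)$. For $z\in(-1,1)$, let $\Gamma_z$ consist of the points $(\frac{i+x}a,\frac{i'+x+z}b)$, over all shared colors and all $x$ with $x,x+z\in[0,1)$. Both lists are sorted, so $\Gamma_z$ is a chain.

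Let $c$ be a grid cell inside one of these rectangles. The set $\Gamma_z\cap c$ is a (possibly empty) segment of slope $a/b$. With respect to $\Gamma_z$, we thus have $W_{1/2}(c)\ge\sqrt{A_cB_c}=A_c\sqrt{a/b}$. As $z$ varies, these segments sweep out $c$, and $\int A_c\,dz=b\cdot\area(c)$. Hence $\int W_{1/2}(c)\,dz\ge\sqrt{ab}\cdot\area(c)$. Integrating the bound $\sum_cf(c)W_{1/2}(c)\le4$ over $z$ gives \eqref{eq:conflict}.

Now let the nodes broadcast their lists and realize $\calP_J(1)$, where the cost of an edge is $1$ if its endpoints name the same color and $0$ otherwise. In a component with $n'$ nodes, the number of monochromatic edges is at most
\[ \sum_{uv}\frac8{\sqrt{|L_u||L_v|}}\le4\sum_v\frac{\deg(v)}{|L_v|}\le112n' . \]
Finally, apply Lemma~\ref{lem:step} with $\Omega=[448]$ and $\eps=1/448$. Call a node \emph{marked} if its outcome is $1$. The cost is the number of monochromatic edges with both endpoints marked, minus the number of marked nodes. The term of an edge has value at most $2\eps^2$, so the cost obtained is at most $224\eps^2n'-\eps n'=-\eps n'/2$. On each monochromatic edge with both endpoints marked, unmark the endpoint with the larger label. At least $n'/896$ nodes stay marked, and they adopt their colors. The running time is dominated by \eqref{eq:time}. \qed

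\section{Shattering to Tiny Components}\label{sec:shatter}

In this section we prove Lemma~\ref{lem:shatter}. Let $p(v)$ be the sum of $\mu(u,v)$ over the uncolored terminals $u\ne v$. A color is \emph{free} for $v$ if no neighbor of $v$ has adopted it.

\paragraph{Sampling a Free Color.}
We search over ranges of colors, in the spirit of \cite{FHN24}. For an interval $I\subseteq[\Lambda+1]$, let
\[ f_v(I)=|I|-\sum_{u\text{ with a color in }I}\mu(u,v) . \]
This function is additive, and $f_v([\Lambda+1])\ge p(v)+1$. A single color has $f_v=1$ if it is free, and $f_v\le0$ otherwise. Since $\Lambda=2^{O(\ell)}$, an uncolored terminal can evaluate $f_v$ on $O(N)$ intervals in $O(1)$ rounds, by adding up counts from its relays.

Starting from $[\Lambda+1]$, terminal $v$ repeatedly splits its interval evenly into at most $N$ parts, and picks a part with probability proportional to $\max(f_v,0)$. It moves from $I$ to a part $I'$ with $f_v(I')>0$ with probability at most $f_v(I')/f_v(I)$. After $O(1)$ steps it reaches a free color, and each color is reached with probability at most $1/(p(v)+1)$.

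\paragraph{The Trial.}
Order the uncolored terminals by increasing $p(v)$, with ties broken by identifier. Each wakes up with probability $1/2$ and, if awake, samples a free color. It adopts this color unless an earlier neighbor sampled it too, which its relays can detect. A trial takes $O(1)$ rounds and keeps the coloring proper.

\begin{lemma}\label{lem:trial}
For every set $S$ of uncolored terminals, the probability that a trial colors none of them is at most $2e^{-|S|/8}$.
\end{lemma}

\begin{proof}
Let $t_v\le1$ be the sum of $\mu(u,v)/(p(v)+1)$ over the awake terminals $u$ that precede $v$. Reveal the random choices in order. Given the past, $v$ gets colored with probability at least $(1-t_v)/2$. Hence the product over $v\in S$ of $\mathbf 1(v\text{ stays uncolored})\cdot e^{(1-t_v)/2}$ has expectation at most $1$. So the probability that all of $S$ stays uncolored while $\sum_{v\in S}t_v\le3|S|/4$ is at most $e^{-|S|/8}$.

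We can write $\sum_{v\in S}t_v=\sum_{u\text{ awake}}c_u$, where $c_u$ is the sum of $\mu(u,v)/(p(v)+1)$ over the $v\in S$ that follow $u$. These have $p(v)\ge p(u)$, so $c_u\le1$. Also $\sum_uc_u\le|S|$. By Hoeffding's inequality, $\sum_{v\in S}t_v$ exceeds $3|S|/4$ with probability at most $e^{-|S|/8}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shatter}]
Run $C\ell$ trials. Lemma~\ref{lem:trial} holds for every partial coloring, so a fixed set of $N$ terminals stays uncolored with probability at most $(2e^{-N/8})^{C\ell}\le e^{-C\ell N/10}$. A connected set of $N$ terminals is the vertex set of a walk of length $2N-2$ in $H$, so there are at most $n\Lambda^{2N}=2^{O(\ell N)}$ such sets. As $\ell N\ge\log n$, a union bound concludes for a large enough constant $C$.
\end{proof}

\section{Overcoming Congestion}\label{sec:congestion}

We restrict the network to the terminals left uncolored by Lemma~\ref{lem:shatter} and to their relays. Each component now has at most $N$ terminals, and $O(N\ell)$ bits cross a link in $O(1)$ rounds.

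\begin{proposition}\label{prop:congest}
The partial coloring of Lemma~\ref{lem:shatter} can be completed w.h.p.\ in $\ell^{3/2}\cdot2^{O(\sqrt{\log\ell})}$ rounds of \congest.
\end{proposition}

The rest of this section proves this by implementing the algorithm of Section~\ref{sec:small}. Short identifiers were used there only as labels in Lemma~\ref{lem:round} and as names in Lemma~\ref{lem:sample}. We provide substitutes for both.

\subsection{Telling Neighbors Apart}\label{sec:identify}
A terminal may see the same neighbor, or the same cluster, through many relays, and it cannot afford to compare identifiers. We resolve this by a doubling scheme reminiscent of amortized equality testing \cite{FKNN95}.

Let the \emph{items} be either the terminals themselves or the clusters. An item is \emph{present} at a relay if it contains one of the relay's terminals. Each relay knows the identifiers of the items present at it.

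\begin{lemma}\label{lem:identify}
In $O(\ell)$ rounds, w.h.p., \textup{(a)} the items get $O(\ell)$-bit labels that are distinct at each relay, and \textup{(b)} each terminal $v$ assigns distinct numbers in $[N]$ to the items present at its relays, and each relay of $v$ learns the numbers of its items.
\end{lemma}

\begin{proof}
An item can broadcast or aggregate $O(\log n)$ bits in $O(r)\le O(\ell)$ rounds.

(a) Each item draws $\Theta(N)$ independent candidates from $[2^{3\ell}]$. The relays flag the candidates also drawn by another of their items, and each item takes an unflagged one. Given the choices of the other items, each candidate is flagged independently with probability at most $2^{-\ell}$. So one is unflagged w.h.p.

(b) An \emph{incidence} is a pair made of a relay of $v$ and an item present at it. Terminal $v$ maintains a partition of the incidences into classes, initially by label, and only refines it. The incidences of an item always stay together, so there are at most $N$ classes, which $v$ numbers. A class has at most one incidence per relay, hence at most $\Lambda$ in all. It is \emph{mixed} if it involves more than one item.

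Choose $b_0=O(\ell)$ with $2^{b_0}>\max(N^4,\Lambda)$. Let $b_i=2^ib_0$ and $k_i=C(\log n)/b_i$, with the constant $C$ large enough that $k_0\ge N$. We run steps $i=0,1,\dots$ as long as $k_i\ge1$, and keep the invariant that at most $k_i$ classes are mixed before step $i$. After these $O(\ell)$ steps no class is mixed, as required.

For step $i$, each item has an independent uniform \emph{fingerprint} in a prime field of size between $2^{b_i}$ and $2^{b_i+1}$. The fingerprints of an item have $O(\log n)$ bits in total, and it sends them to its relays beforehand. In a class $x$ with $m$ incidences, $v$ gives one incidence the coefficient $m-1$ and the others $-1$. It sends each relay the class numbers and coefficients of its incidences. Let $y_x$ be the resulting linear combination of fingerprints. If $x$ is not mixed, then $y_x=0$. If $x$ is mixed, some item has a total coefficient between $-\Lambda$ and $-1$, so $y_x$ is uniform. These values are independent across classes.

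Each relay sends its contribution to the sums $\sum_xy_xx^e$, for $0\le e<2\lfloor k_i\rfloor$. This takes $O(k_ib_i)=O(\log n)$ bits. The vector $y$ has at most $k_i$ nonzero entries and Vandermonde matrices are invertible, so these sums determine $y$. For each class with $y_x\ne0$, terminal $v$ collects the fingerprints, again in $O(k_ib_i)$ bits per link, and splits the class by fingerprint.

A class that is still mixed either had $y_x=0$ or contains two items with equal fingerprints. For each of these two kinds, the probability of having more than $k_{i+1}/2$ such classes is at most $(N^22^{-b_i})^{k_{i+1}/2}\le n^{-C/8}$. So the invariant holds w.h.p.
\end{proof}

We apply Lemma~\ref{lem:identify} once to the terminals. Each terminal $v$ then knows its degree $\deg(v)<N$, and \emph{designates} one common relay for each neighbor. We also apply it whenever the clusters are rebuilt, which costs $O(\ell^{3/2}\log\ell)$ rounds overall. It tells each terminal whether it is active.

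\paragraph{Learning Lists.}
Recall $f_v$ from Section~\ref{sec:shatter}. Terminal $v$ keeps at most $\deg(v)+1$ disjoint intervals whose $f_v$-values are positive and sum to at least $\deg(v)+1$, starting from $[\Lambda+1]$. It bisects all of them, discards the parts with $f_v\le0$, and keeps $\deg(v)+1$ of the others if there are more. This preserves the invariant. After $O(\ell)$ rounds the intervals are single colors, and $v$ has $\deg(v)+1$ free colors. From then on, sending a list to a relay takes $O(1)$ rounds, and so does learning the colors newly adopted by neighbors.

\subsection{Sampling Centers}
We implement Lemma~\ref{lem:sample}. Call each pair $(w,\rho)$, for a node $w$ and $0\le\rho\le r$, a \emph{state}. In $O(r)$ rounds, each state learns the maximum of $h$ over the terminals within distance $\rho$ of $w$, if there are any. Draw an arc from $(w',\rho-1)$ to $(w,\rho)$ if $w'$ is equal or linked to $w$ and the two maxima agree. A terminal $z$ belongs to $F_h(w,\rho)$ if and only if there is a directed path from $(z,0)$ to $(w,\rho)$. We communicate along these arcs one layer at a time, in either direction. Each link carries $O(1)$ arcs per layer.

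\paragraph{Counting, for (S1) and (S2).}
We use the sketches of \cite{FM85}, as is done in \cite{FHN25}. Each terminal draws $\Theta(\log n)$ independent geometric variables of parameter $1/2$, capped at $10\ell$, and the states propagate coordinatewise maxima along the arcs. For $i<10\ell$, the maximum of $k$ such variables is at most $i$ with probability $(1-2^{-i})^k$. So for a set of size $1\le k\le2^{2\ell}$, the median coordinate is $\log k\pm O(1)$ w.h.p. This estimates each $|F_h(v,\rho)|$ up to a constant factor, which gives (S1). The same procedure, run backward from the clients, gives (S2). Both take $O(r\log\ell)$ rounds.

\paragraph{Naming, for (S3).}
Each terminal draws a random name of $b=\lfloor(\log n)/(B\ell^3)\rfloor$ bits. Since $B\le2^{0.6\ell}$, we have $b\ge4\ell$. Order the terminals of a component arbitrarily. The probability that $k$ of them repeat an earlier name is at most $(N^22^{-b})^k\le2^{-bk/2}$. So w.h.p.\ there are $O(B\ell^3)$ repetitions.

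Each state computes the $B$ smallest distinct names in its set $F_h(w,\rho)$, or all of them if there are fewer. It gets them by merging the names held by its predecessors, and for each name it keeps a pointer to one predecessor that holds it. A client $c$ is rich if it obtains $B$ names. Following the pointers then leads to $B$ terminals of $F_c$ with distinct names, which form $R_c$. Any other client has $|F_c|\le B+O(B\ell^3)\le U^{1/2+4\nu}$, as (S3) requires.

\paragraph{Exchanges.}
The announcements of the terminals reach the clients along the reversed pointers, so a rich client $c$ knows $x_z$ for all $z\in R_c$. For each such $z$, it adds up the vectors of its own terms and sends the result along the pointers. Each state adds together the vectors that it receives for the same name. As it has only one pointer per name, each vector reaches the intended terminal exactly once.

All entries have magnitude $2^{O(\ell)}$, and clients round them to multiples of $2^{-\ell^2}$. By Lemma~\ref{lem:step}, the total effect on $\Phi_T$ is at most $2^{O(\ell)-\ell^2}$. So \eqref{eq:potential} still holds if $Q\ne\emptyset$, and there is nothing to prove otherwise. An arc carries at most $B$ vectors, each with $O(b\log\ell)$ entries of $O(\ell^2)$ bits, which makes $O(\log n)$ bits. An exchange therefore takes $O(r)$ rounds. Since $\log\log b=O(\log\ell)$, the running time is as stated in Lemma~\ref{lem:sample}.

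\subsection{Shortening Lists and Rounding}
In each stage of Lemma~\ref{lem:shorten}, the active terminals send their lists to their relays. The relay that $v$ designated for $u$ can then evaluate all values of $\phi$ that concern $u$ and $v$. These are dyadic numbers of $O(\ell)$ bits.

To find balanced offsets, each big terminal draws $Z=\lceil C(\log n)/s'^{2/3}\rceil$ independent offsets and sends them to its relays. This gives each cluster $Z$ independent attempts, one of which is balanced w.h.p.\ by \eqref{eq:unbalanced}. Each relay of a big terminal $v$ sends $v$ its contribution to both sums in \eqref{eq:balanced}, for each attempt, each pair $(i,\sigma)$ and each of the at most $D$ clusters that $v$ has numbered. Since $g\le s'^{1/9}$, $D\le s'^{1/4}$ and $s'\le2^\ell$, the number of bits is
\[ O(Zg^2D\ell)=O(Zs'^{2/3})=O(\log n) . \]
For each of these clusters, $v$ answers with $Z$ bits that indicate which attempts violate \eqref{eq:balanced}. The relays and then the cluster trees combine the answers by bitwise OR, and each center picks an attempt that nobody rejected. To choose $\sigma$, the cluster adds up $g$ numbers of $O(\ell)$ bits along its tree. A stage thus takes $O(r)$ rounds.

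Finally, we run Lemma~\ref{lem:round} with the labels of Lemma~\ref{lem:identify}. The relays know which sublists intersect, and report this to their terminals. A participating terminal $v$ has at most $d=2^{O(\sqrt\ell)}$ neighbors in the graph being rounded, and its designated relays forward their broadcasts. This needs $\ell\cdot\poly(d)=O(\log n)$ bits per link, so each round is simulated in $O(1)$ rounds. This completes the proof of Proposition~\ref{prop:congest}. \qed

\appendix
\section{Concentration Inequality}

\begin{lemma}\label{lem:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,b]$. For $0<\delta\le1$ and $t>0$,
\[ \Pr\big(X\ge(1+\delta)\Exp[X]+t\big)\le\exp\left(-\frac{\delta t}{3b}\right) . \]
\end{lemma}

\begin{proof}
Scale so that $b=1$, and let $a=\delta\Exp[X]+t$. Bernstein's inequality bounds the probability by $\exp(-a^2/(2\Exp[X]+2a/3))$. The denominator is at most $3a/\delta$, and $a\ge t$.
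\end{proof}

\end{document}
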